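\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}
\usepackage[margin=1.25in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem*{con}{Conventions}
\newtheorem{definition}[equation]{Definition}

\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\YY}{\mathcal{Y}}
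\newcommand{\DD}{\mathbf{D}}
\newcommand{\eps}{\varepsilon}

\title[Integral points and big monodromy]{The Lang--Vojta conjecture for families with big monodromy and Hodge level at least five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the integral points on a variety over a number field are not Zariski dense if it carries a smooth projective family with big monodromy and Hodge level at least five. We assume nothing about the sizes of the Hodge numbers or the semisimplicity of Galois representations. We give applications to the Shafarevich conjecture for complete intersections and to complements of dual varieties.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The Lang--Vojta conjecture predicts that the integral points on a variety of log general type over a number field are not Zariski dense. Varieties with a generically finite period map are of log general type \cite{Zuo}, and so form a natural test class. Faltings \cite{Fal83} settled the case where the period map comes from a family of abelian varieties. In this paper we prove the conjecture at the other end of the range, where the Hodge filtration is long, provided that the monodromy is as large as possible.

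\subsection{Big monodromy and integral points}
Let $K\subset\CC$ be a number field and $Y$ a smooth variety over $K$. Let $f\colon X\to Y$ be a smooth projective morphism of relative dimension $n$, and let $w\le n$. The local system $R^wf_*\QQ$ is the direct sum of its invariants and a complement $\VV$, the \emph{variable part}, which carries a non-degenerate $(-1)^w$-symmetric pairing. We say that $\VV$ has \emph{big monodromy} if the identity component of the Zariski closure of its monodromy group is the full symplectic or special orthogonal group. The \emph{Hodge level} of $\VV$ is the largest value of $p-q$ with $\VV^{p,q}\neq0$, and we call the rank of this piece the \emph{top Hodge number}. The \emph{period dimension} is the dimension of the image of the period map.

\begin{theorem}[Non-density]\label{thm:main}
Suppose that $\VV$ has big monodromy, and that either
\begin{enumerate}
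\item the Hodge level is at least $5$; or
\item the Hodge level is at least $3$ and the top Hodge number is at least $2\sqrt m-1$, where $m$ is the period dimension.
\end{enumerate}
Then, for every finite set $S$ of places of $K$ and every model $\YY$ of $Y$ over $\OO_{K,S}$, the set $\YY(\OO_{K,S})$ is not Zariski dense in $Y$.
\end{theorem}

The closest earlier result is due to Lawrence and Venkatesh \cite[Thm.~10.1]{LV}, whose method of $p$-adic period maps we follow. They work over $\QQ$ and assume big monodromy together with two inequalities between $\dim Y$ and the Hodge numbers of the adjoint variation. These inequalities require the Hodge numbers to be well spread out. They fail, for instance, when the middle Hodge number dominates, however large the level is. One of them is there to deal with the possibility that the Galois representations of the fibres are not semisimple. Lawrence--Sawin \cite{LS} and Kr\"amer--Maculan \cite{KM} developed the method over arbitrary number fields for subvarieties of abelian varieties, again subject to numerical conditions. In Theorem~\ref{thm:main}(1) no such condition remains.

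\subsection{The exceptional set}
The strong form of the conjecture asks for one proper closed subset which accounts for all but finitely many integral points over every number field.

\begin{theorem}[Uniform exceptional set]\label{thm:strong}
Under the hypotheses of Theorem \ref{thm:main}, there is a proper closed subset $\Delta\subset Y$ with the following property. For every finite extension $K\subset K'\subset\CC$, every finite set $S$ of places of $K'$ and every model $\YY$ over $\OO_{K',S}$, the points of $\YY(\OO_{K',S})$ outside $\Delta$ lie in finitely many fibres of the period map. In particular they are finite in number if the period map has finite fibres.
\end{theorem}

We deduce this from Theorem \ref{thm:main} by the argument of Baldi, Klingler and Ullmo \cite{BKU2}, who obtained such a statement over $\QQ$ for the hypersurfaces covered by \cite{LV}.

\subsection{Applications}
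Let $T=(d_1,\dots,d_c;n)$ with all $d_i\ge2$, and let $\Hilb_T$ be the Hilbert scheme of smooth complete intersections of multidegree $(d_1,\dots,d_c)$ in $\PP^{n+c}$. The Shafarevich conjecture for complete intersections \cite[Conj.~1.4]{JL17} asserts that only finitely many of them over $K$, up to linear isomorphism, have good reduction outside $S$. It is known in Hodge level at most one \cite[Thm.~1.1]{JL17}. Non-density is known over $\QQ$ for hypersurfaces of large dimension and degree \cite[Prop.~10.2]{LV}, \cite{Ji}. We prove the conjecture away from a fixed closed subset in every Hodge level at least five.

\begin{theorem}\label{thm:ci}
Suppose that $T$ has Hodge level at least $5$. There is a proper closed $\PGL_{n+c+1}$-invariant subset $\Delta\subset\Hilb_{T,\QQ}$ such that, for all $K$ and $S$, the complete intersections in $(\Hilb_T\setminus\Delta)(K)$ with good reduction outside $S$ form finitely many $K$-linear isomorphism classes.
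\end{theorem}

The hypothesis holds if $n\ge5$ and the canonical bundle is nef. It also holds if $n\ge15$ and some $d_i$ is at least $3$.

Complements of irreducible hypersurfaces in projective space are among the hardest cases of the Lang--Vojta conjecture. Results are known for branch loci of projections \cite{Fal02,Zan} and for dual varieties of curves \cite{CGMP}. Our second application concerns dual varieties in higher dimension.

\begin{theorem}\label{thm:dual}
Let $W\subset\PP^N_K$ be a smooth projective variety and $Y$ the complement of its dual variety in the dual projective space. Suppose that either
\begin{enumerate}
\item $\dim W\ge6$ and $\HH^0(W,\omega_W(1))\ne0$; or
\item $\dim W\ge4$ and $h^0(\omega_W(1))-h^0(\omega_W)\ge2\sqrt N-1$.
\end{enumerate}
Then the integral points on $Y$ are not Zariski dense over any number field.
\end{theorem}

By Riemann--Roch, (2) holds for every $W$ of dimension at least $4$ embedded by a sufficiently high power of an ample line bundle.

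Our results do not show that $\Delta$ is empty, so the full Shafarevich conjecture for complete intersections remains open. We also do not treat Hodge level at most two, or levels three and four when the top Hodge number is small, as it is for Calabi--Yau families with several moduli.

\subsection{The method}
As in \cite{LV}, we show that the $p$-adic periods of the integral points lie in a subvariety of a flag variety of codimension at least $m$, and conclude by the Ax--Schanuel theorem. Two new estimates make this possible for arbitrary Hodge numbers. The first is that $m$ is at most \emph{every} Hodge number other than the two extreme ones (Proposition \ref{prop:bound}). The second is a lower bound for the codimension (Proposition \ref{prop:kernel}). To obtain it we choose a maximal isotropic subrepresentation of each Galois representation, and retain about it only the sign of its degree at one place above $p$. The codimension is then at least the dimension of the kernel of an explicit linear map.

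\subsection*{Outline of the paper}
In \S\ref{sec:period} we recall the transcendence properties of period maps and bound the period dimension. The linear algebra is carried out in \S\ref{sec:linear}, and \S\ref{sec:galois} collects what we need on Galois representations. Theorems \ref{thm:main} and \ref{thm:strong} are proved in \S\ref{sec:proofs}, and the applications in \S\ref{sec:applications}.

\begin{con}
Varieties are quasi-projective and geometrically integral. A \emph{model} is a separated finite type scheme with the given generic fibre. A closed subset has codimension at least $m$ if all its components do. We write $x^+=\max(x,0)$.

We centre Hodge filtrations at zero. Thus they are indexed by $I=\ZZ+w/2$, we write $h_j$ for the rank of $\VV^{w/2+j,\,w/2-j}$, and the pairing satisfies $(F^j)^\perp=F^{1-j}$. The Hodge level is $2k$, so that $h_k$ is the top Hodge number. We speak of the \emph{orthogonal case} if $I=\ZZ$ and of the \emph{symplectic case} otherwise. The least positive element of $I$ is denoted by $\eps$.
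\end{con}

\section{Period maps}\label{sec:period}
In this section $\VV$ has big monodromy and level $2k\ge3$. Let $V$ be a fibre of $\VV_\CC$ and $G$ its symplectic or special orthogonal group.

\subsection{Preliminaries}\label{sec:prelim}
Let $\overline X$ be a smooth compactification of $X$ over $K$ and $\xi$ a relatively ample class. By the theorem of the fixed part \cite[Thm.~4.1.1]{HodgeII}, $\VV_y$ is the orthogonal complement of the image of $\HH^w(\overline X)\to\HH^w(X_y)$ for the pairing $\int\alpha\cup\beta\cup\xi^{n-w}$. This description makes sense in \'etale and de Rham cohomology, and is respected by the comparison isomorphisms. In particular the Hodge numbers, the period dimension $m$ and the property of having big monodromy do not depend on the embedding of $K$ into $\CC$.

The group $G$ is semisimple \cite[Cor.~4.2.9]{HodgeII}, so it is not $\mathrm{SO}_2$, and it acts irreducibly on $V$. Hence no non-zero proper step of the Hodge filtration is flat. It follows that $m\ge1$ and, by Griffiths transversality, that $h_j\ge1$ for $|j|\le k$. Thus $G$ is almost simple, and it acts transitively on the variety $\FF$ of filtrations of $V$ with $(F^j)^\perp=F^{1-j}$ and $\dim\gr^j=h_j$. The horizontal distribution on $\FF$ is proper, so $m<\dim\FF$. Let $\Phi\colon\widetilde Y\to\FF$ be the period map on the universal cover of $Y(\CC)$.

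\subsection{The Ax--Schanuel theorem}
We use the following form of \cite[Thm.~1.1]{BT}.

\begin{theorem}[Bakker--Tsimerman]\label{thm:AS}
Let $Z\subset\FF$ be a closed algebraic subset and $U$ an irreducible component of $\Phi^{-1}(Z)$ with $\codim U<\codim Z$. Then the image of $U$ in $Y_\CC$ lies in a proper weakly special subvariety. In particular it is not Zariski dense.
\end{theorem}

By Andr\'e's theorem \cite[Thm.~1]{Andre}, the connected monodromy group of a subvariety through a Hodge generic point is normal in $G$. It is therefore trivial or equal to $G$, and for a proper weakly special subvariety it is trivial. So if $U$ in Theorem~\ref{thm:AS} contains a Hodge generic point, then $\Phi(U)$ is a point.

\begin{corollary}\label{cor:AS}
If $\codim Z\ge m$, then no irreducible component $U$ of $\Phi^{-1}(Z)$ has Zariski dense image in $Y_\CC$.
\end{corollary}
\begin{proof}
Every component of every fibre of $\Phi$ has codimension at most $m$. Suppose that $\Phi$ is not constant on $U$. Near a general point of $U$, the fibre through that point is then a proper analytic subset of $U$. Hence $\codim U<m$, and Theorem \ref{thm:AS} applies. If $\Phi(U)$ is a point, apply the theorem to that point instead, using $m<\dim\FF$.
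\end{proof}

\subsection{Bounding the period dimension}
Bounds for $m$ which are linear in the Hodge numbers were first found by Khelifa \cite{Khe}; they involve sums of Hodge numbers. We need a bound by each one separately.

\begin{proposition}\label{prop:bound}
We have $m\le h_j$ for all $j\in I$ with $|j|<k$.
\end{proposition}
\begin{proof}
By symmetry we may assume that $j\ge0$, so that $F^{j+1}$ is non-zero and isotropic. Let $e$ be its dimension. Choose a Hodge generic point $y\in\widetilde Y$ at which $d\Phi$ has rank $m$, and a non-zero vector $v\in F_y^{j+1}$. Put $Z=\{F\in\FF: v\in F^{j+1}\}$. The non-zero isotropic vectors form one $G$-orbit, of dimension at least $\dim V-1$. Counting pairs $(F,v)$ therefore gives
\[
\codim Z\ge\dim V-1-e=h_j+\sum_{i<j}h_i-1>h_j.
\]

The total space of the bundle $F^{j+1}$ over $\widetilde Y$ has dimension $\dim Y+e$, and maps tautologically to $V$. By Griffiths transversality the differential of this map at a point over $y'$ has image in $F^j_{y'}$, so it has rank at most $e+h_j$. Hence the fibre over $v$, which is $\Phi^{-1}(Z)$, has a component $U$ through $y$ with $\codim U\le h_j$. By Theorem~\ref{thm:AS} and the remark following it, $\Phi(U)$ is a point. As $d\Phi$ has rank $m$ at $y$, we get $m\le\codim U\le h_j$.
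\end{proof}

\subsection{The $p$-adic period map}\label{sec:padic}
Choose $S$ large enough that $f$ extends to a smooth projective morphism over a smooth model $\YY/\OO_{K,S}$, with locally free Hodge and de Rham cohomology. Let $v\notin S$ be a place with $K_v=\QQ_p$ and $p$ odd, and let $\Omega\subset\YY(\OO_v)$ be a residue disc. Parallel transport for the Gauss--Manin connection converges on $\Omega$ and is compatible with the crystalline Frobenius \cite[\S3]{LV}. It identifies the de Rham fibres of $\VV$ at the points of $\Omega$, tensored with $\CC_p$, with a single space $D$ carrying a pairing and a linear Frobenius $\varphi$. The Hodge filtrations give a map $\Phi_v$ from $\Omega$ to the flag variety $\FF$ of $D$.

The next lemma is \cite[Lem.~9.3]{LV} with $m$ in place of $\dim Y$, and has the same proof.

\begin{lemma}\label{lem:padic}
Let $Z\subset\FF$ be closed of codimension at least $m$. Then the set of $y\in\Omega\cap Y(K)$ with $\Phi_v(y)\in Z$ is not Zariski dense in $Y$.
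\end{lemma}
\begin{proof}
Suppose that it is dense. The map $\Phi_v$ is a point of $\FF$ over the Tate algebra $R$ of the closed polydisc over $\CC_p$ underlying $\Omega$. Let $J\subset R$ be the ideal of the preimage of $Z$. As $R$ is noetherian, some prime $\mathfrak p\supset J$ vanishes on a Zariski dense set of $K$-points. Let $y_0$ be one of them, and replace $\YY$ by an affine neighbourhood of its reduction. If a regular function on $Y_{\CC_p}$ lies in the completion of $J$ at $y_0$, then it lies in $\mathfrak p$ by Krull's intersection theorem, and so it is zero.

Now choose an isomorphism $\CC_p\cong\CC$, and embed $K$ into $\CC$ through it. The formal expansions at $y_0$ of the $p$-adic and complex period maps agree, since both are given by the formal flat sections of the same connection over $K$. By Corollary \ref{cor:AS}, some non-zero regular function vanishes on the germ of $\Phi^{-1}(Z)$ at $y_0$. A power of it lies in the completion of $J$, which is a contradiction.
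\end{proof}

\section{Graded and filtered spaces}\label{sec:linear}
In this section we work over an algebraically closed field of characteristic zero. For a vector space $C$, put $\mathsf S(C)=\Sym^2C$ and $\eta=1$ in the symplectic case, and put $\mathsf S(C)=\bigwedge^2C$ and $\eta=-1$ in the orthogonal case. For subspaces $U,U'\subset C$ we write $U\cdot U'\subset\mathsf S(C)$ for the span of the products. If $i=\dim(U\cap U')$, then
\begin{equation}\label{eq:product}
\dim U\cdot U'=\dim U\dim U'-i(i-\eta)/2.
\end{equation}

\subsection{A kernel estimate}
Let $C=\bigoplus_{j\in I}C_j$ be a finite-dimensional graded space, with projections $\pi_j$. Let $F$ be a decreasing filtration of $C$ with
\[
\dim\gr_F^jC=\dim C_j=:c_j\qquad(j\in I).
\]
No other relation between the grading and the filtration is assumed. Using the projection to degree zero, define
\[
\kappa(C,F)=\dim\ker\Big(\sum_{j\in I}F^j\cdot F^{1-j}\longrightarrow\mathsf S(C)_0\Big).
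\]

\begin{proposition}\label{prop:kernel}
Let $m\ge1$ be an integer and let $b\in I$ with $b\ge\eps+1$. Suppose that $C_j=0$ for $|j|>b+1$, that $c_0\ge1$ in the orthogonal case, and that
\[
\sum_jjc_j\ge0,\qquad c_\eps+c_{-\eps}\ge m,\qquad c_j+c_{-j}\ge2\sqrt m-1\quad(\eps<j\le b).
\]
Then $\kappa(C,F)\ge m$.
\end{proposition}

Comparing the dimensions of source and target does not suffice, as the target may be much the larger. We shall instead restrict the map to a subspace with small image.

\begin{proof}
Write $\kappa=\kappa(C,F)$, $x=c_\eps$ and $y=c_{-\eps}$. For $j>0$ put $\delta_j=c_j-c_{-j}$. In each pair $\{j,-j\}$ with $j>0$, choose an index at which $c$ is least, and call it \emph{minor}.

\emph{Step 1: choice of a degree.} For $\eps<j\le b$ put
\[
p_j=\sum_{i>j}\delta_i^+,\qquad\lambda_j=-\delta_j-2p_j.
\]
Let $a$ be an index at which $\lambda_j$ is least, and put $\lambda=\lambda_a^+$. We claim that
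\begin{equation}\label{eq:lambda}
2\lambda\le(x-y)^+.
\end{equation}
Indeed, if $\lambda>0$, then $\delta_j\le-\lambda-2p_b$ for all $\eps<j\le b$, while $\delta_{b+1}\le p_b$. Hence
\[
0\le\sum_{j>0}j\delta_j\le\eps(x-y)-b(\lambda+2p_b)+(b+1)p_b\le\eps(x-y)-b\lambda.
\]
As $b\ge2\eps$, the claim follows. Now put
\[
\rho=c_a+p_a,\qquad e=\sum_{|j|<a}c_j,\qquad r=\min(\rho,e).
\]
By the definition of $\lambda$ we have
\begin{equation}\label{eq:rho}
2\sqrt m-1\le c_a+c_{-a}\le2\rho+\lambda.
\end{equation}

\emph{Step 2: choice of a subspace.} We construct $B\subset F^{1-a}$ of dimension $r+e$ such that
\begin{enumerate}
\item[(i)] $\pi_j(B)=0$ for every minor index $j$ with $|j|>a$;
\item[(ii)] $\dim(B\cap F^j)\ge r+\sum_{j\le i<a}c_i$ for $1-a\le j\le a$;
\item[(iii)] $\dim\pi_a(B)\cdot\dim\pi_{-a}(B)\le r(r+\lambda)$.
\end{enumerate}
Condition (i) defines a subspace of $C$ of codimension $\sum_{j>a}c_j-p_a$. For $j\le a$, this subspace meets $F^j$ in dimension at least $\rho+\sum_{j\le i<a}c_i$. So there is a subspace $B_0\subset F^{1-a}$ of dimension $\rho+e$ which satisfies (i), and satisfies (ii) with $\rho$ in place of $r$. Every subspace $B\subset B_0$ of dimension $r+e$ then satisfies (i) and (ii). For (iii) it suffices to arrange that
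\[
\dim\pi_a(B)\le r,\qquad\dim\pi_a(B)+\dim\pi_{-a}(B)\le2r+\lambda.
\]
If $r=\rho$, then $B=B_0$ works by \eqref{eq:rho}. Suppose that $r=e<\rho$. The kernel of $\pi_a$ on $B_0$ has dimension at least $e$. By \eqref{eq:rho}, the dimensions of the kernels of $\pi_a$ and $\pi_{-a}$ on $B_0$ add up to at least $2e-\lambda$. Choose subspaces of these two kernels, the first of dimension at least $e$, whose dimensions add up to a number between $2e-\lambda$ and $2e$. Any $B\subset B_0$ of dimension $2e$ containing both has the required properties.

\emph{Step 3: the count.} Choose $E\subset B\cap F^a$ of dimension $r$. For $|j|<a$ put $r_j=\min(r,c_j)$, and choose $E_j\subset C_j$ of dimension $r_j$ containing $\pi_j(E)$. Define
\[
B'=\{v\in B:\pi_j(v)\in E_j\text{ for all minor $j$ with }|j|<a\},\qquad Q=B'\cap F^\eps.
\]
Put $Q'=Q$ in the symplectic case, and $Q'=\{v\in B'\cap F^0:\pi_0(v)\in E_0\}$ in the orthogonal case. Both $Q$ and $Q'$ contain $E$. The space $E\cdot B+Q\cdot Q'$ lies in $\sum_jF^j\cdot F^{1-j}$. By (i) and the definitions, its projection to degree zero lies in
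\[
P=\pi_a(B)\cdot\pi_{-a}(B)+\sum_{|j|<a}E_j\cdot C_{-j}.
\]
By (iii) and \eqref{eq:product},
\[
\dim P\le r(r+\lambda)+\sum_{0<j<a}(r_jc_{-j}+r_{-j}c_j-r_jr_{-j})+\big[r_0c_0-r_0(r_0+1)/2\big],
\]
where the bracket is present only in the orthogonal case.

Put $u=x-(\min(x,y)-r)^+$. The space $B'$ has codimension at most $\sum_{0<j<a}(\min(c_j,c_{-j})-r)^+$ in $B$. So (ii) gives $\dim Q/E\ge u$, and also $\dim Q'/E\ge u+r_0$ in the orthogonal case. By \eqref{eq:product}, the image of $Q\cdot Q'$ in $\mathsf S(B/E)=\mathsf S(B)/E\cdot B$ has dimension at least $u(u-1)/2$, and at least $u(u+1)/2$ if $r\ge1$.

Suppose that $r=0$. Then $P=0$ and $\rho=0$. We have $\lambda\ge\sqrt m$ by \eqref{eq:rho} and $u\ge2\lambda$ by \eqref{eq:lambda}. Hence $\kappa\ge\lambda(2\lambda-1)\ge m$.

From now on $r\ge1$. Since $\dim E\cdot B=r(r+e)-r(r-\eta)/2$, subtracting $\dim P$ gives
\[
\kappa\ge\sum_{0<j<a}\psi_j-\frac{d(d+1)}2-r\lambda+\frac{u(u+1)}2,
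\]
where
\[
\psi_j=c_j(r-r_{-j})+c_{-j}(r-r_j)+r_jr_{-j},
\]
and where $d=r-1$ in the symplectic case and $d=r-r_0$ in the orthogonal case.

Put $t=\sum_{\eps<j<a}(c_j+c_{-j})$. In both cases $0\le d\le r-1$, and $d\le x+y+t$ because $r\le e$. Hence $d(d+1)$ is at most $r(r-1)$ and at most $r(x+y+\min(r,t))$. On the other hand
\[
\psi_j\ge r(r_j+r_{-j})-r_jr_{-j}\ge r(r_j+r_{-j})/2,
\]
so the terms $\psi_j$ with $j>\eps$ add up to at least $r\min(r,t)/2$. We conclude that
\begin{equation}\label{eq:master}
\kappa\ge\psi_\eps-\frac r2\min(r-1,x+y)-r\lambda+\frac{u(u+1)}2.
\end{equation}

\emph{Step 4: conclusion.} Suppose first that $x,y\ge r$. Then $r<e$, so $r=\rho$. We have $\psi_\eps=r^2$, and $u\ge r+2\lambda$ by \eqref{eq:lambda}. Thus \eqref{eq:master} and \eqref{eq:rho} give
\[
\kappa\ge r^2+r+r\lambda+2\lambda^2+\lambda\ge\Big(r+\frac{\lambda+1}2\Big)^2-\frac14\ge m-\frac14.
\]
As $\kappa$ is an integer, $\kappa\ge m$.

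In the remaining cases $u=x$. We use \eqref{eq:lambda} and \eqref{eq:master} to show that $\kappa\ge x+y$, which suffices.

If $y<r\le x$, then $\psi_\eps=x(r-y)+ry\ge r^2$, and so
\[
2\kappa\ge r(r+1)-r(x-y)+x(x+1)\ge rx+x+r(1+y)\ge2x+2y.
\]

If $x<r\le y$, then $\lambda=0$ and $\psi_\eps=y(r-x)+rx\ge y+r(r-1)$. Hence $\kappa\ge y+x(x+1)/2\ge x+y$.

Finally, if $x,y<r$, then $\psi_\eps=r(x+y)-xy$, and so
\[
2\kappa\ge r(x+y)-2xy-r(x-y)^++x(x+1).
\]
For $x\ge y$ the right-hand side is $2y(r-x)+x(x+1)\ge2y+2x$. For $x<y$ it is $x(r-y)+y(r-x)+x(x+1)\ge x+2y+x$, because $r-x\ge2$.
\end{proof}

\subsection{Filtrations with a given subquotient}
Let $D=\bigoplus_{|j|\le k}D_j$ be a graded space with $k\ge3/2$ and $\dim D_j=h_j\ge1$. Suppose that it has a non-degenerate pairing, symmetric or alternating according to the case, for which $D_i\perp D_j$ unless $i+j=0$. Let $G$ and $\FF$ be the associated group and flag variety, as in \S\ref{sec:period}.

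\begin{definition}
A \emph{compatible pair} $(A,F)$ consists of a graded isotropic subspace $A\subset D$ and a filtration $F\in\FF$ such that $\dim\gr_F^jA=\dim A_j$ for all $j$. Two compatible pairs $(A,F)$ and $(A',F')$ are \emph{equivalent} if $\dim A_j=\dim A_j'$ for all $j$ and there is an isometry $A'^\perp/A'\cong A^\perp/A$ respecting the gradings and the induced filtrations.
\end{definition}

For a compatible pair, duality gives $\dim\gr_F^jA^\perp=\dim(A^\perp)_j$ as well.

\begin{proposition}\label{prop:codim}
Let $m\ge1$ be an integer with $m\le h_j$ for $|j|<k$. Suppose that $k\ge5/2$ or that $h_k\ge2\sqrt m-1$. Let $(A,F)$ be a compatible pair with $\sum_jj\dim A_j\ge0$. Then there is a closed subset $Z\subset\FF$ of codimension at least $m$ which contains $F'$ for every pair $(A',F')$ equivalent to $(A,F)$.
\end{proposition}
\begin{proof}
Put $C=A^\perp$. Let $L$ be the group of graded isometries of $D$, and $N$ the group of isometries which preserve $A$ and act trivially on $C/A$. Let $Z$ be the closure of $LNF$.

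We first show that $F'\in Z$. Choose graded isotropic complements to $A^\perp$ and $A'^\perp$. Then the given isometry and any graded isomorphism $A'\cong A$ extend to an element of $L$. So we may assume that $A'=A$, and that $F$ and $F'$ induce the same filtration on $C/A$. The stabilisers of $A$ and $F$ in $G$ are parabolic, so they contain a common maximal torus. Hence there is an isotropic complement $A^-$ to $C$ such that $F$ is a direct sum of filtrations on $A$, $A^-$ and $(A\oplus A^-)^\perp\cong C/A$. Thus $F$ is determined by $A^-$ and the filtrations it induces on $A$ and $C/A$. The same holds for $F'$. Now $N$ acts transitively on the possible $A^-$, with stabiliser $\GL(A)$. Therefore $F'\in NF$.

By generic smoothness, there is some $F''\in NF$ for which
\[
\codim Z=\dim\mathfrak g/(\mathfrak l+\mathfrak n+\mathfrak p),
\]
where $\mathfrak g,\mathfrak l,\mathfrak n,\mathfrak p$ are the Lie algebras of $G$, $L$, $N$ and the stabiliser of $F''$. Identify $\mathfrak g$ with the dual of $\mathsf S(D)$ by sending $\gamma$ to $v\cdot v'\mapsto\langle\gamma v,v'\rangle$. Then $\mathfrak n$ kills $\mathsf S(C)$, the algebra $\mathfrak l$ kills $\mathsf S(D)_j$ for $j\ne0$, and $\mathfrak p$ kills each $F''^j\cdot F''^{1-j}$. Hence $\codim Z\ge\kappa(C,F''|_C)$.

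It remains to check the hypotheses of Proposition \ref{prop:kernel}. As $N$ preserves $C$, we have $\dim\gr^j_{F''}C=\dim C_j=:c_j$. Since $C/A$ is self-dual, $\sum jc_j=\sum j\dim A_j\ge0$. Since $D_j/C_j$ is dual to $A_{-j}\subset C_{-j}$, we have $c_j+c_{-j}\ge h_j$ for all $j$; in particular $c_0\ge1$ in the orthogonal case. As $m\ge2\sqrt m-1$, the proposition applies with $b=k-1$ if $k\ge5/2$, and with $b=k$ otherwise.
\end{proof}

\section{Galois representations}\label{sec:galois}
In this section $W$ is a smooth projective variety over $K$. We put $H_\ell=\HH^w_{\text{\'et}}(W_{\overline K},\QQ_\ell)$, and let $M_\ell$ be the Zariski closure of the image of $\mathrm{Gal}(\overline K/K)$ in $\GL(H_\ell)$. The rank of $M_\ell$ depends only on the semisimplification of $H_\ell$. If $v\mid p$ is a place of good reduction with $K_v=\QQ_p$, and $U$ lies in the Tannakian category generated by $H_p$, we put
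\[
\DD_v(U)=D_{\mathrm{cris}}(U|_{K_v})\otimes_{\QQ_p}\CC_p.
\]
This is a filtered vector space with a linear Frobenius $\varphi$.

\subsection{Frobenius tori}
We call a place $v$ of good reduction \emph{generic} if the Frobenius eigenvalues at $v$ generate a multiplicative group whose rank is that of $M_\ell$. The following is due to Serre \cite{SerreRibet}; see also \cite[\S6]{LP92} and \cite[\S1]{LP97}.

\begin{theorem}[Serre]\label{thm:serre}
The rank of $M_\ell$ is independent of $\ell$. After replacing $K$ by a finite extension, the generic places have density one.
\end{theorem}

The idea of choosing a place at which Frobenius is at least as regular as the Hodge cocharacter comes from \cite[Lem.~10.4]{LV}. We need it in a form which applies to subquotients.

\begin{lemma}\label{lem:grading}
Let $v\mid p$ be a generic place with $K_v=\QQ_p$. Then the spaces $\DD_v(U)$ have gradings, functorial in $U$ and compatible with tensor products, such that
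\begin{enumerate}
\item each generalised eigenspace of $\varphi$ lies in a single degree;
\item $\dim\DD_v(U)_i=\dim\gr^i\DD_v(U)$ for all $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
The functor $\DD_v$ is a fibre functor on the representations of $M_p$. As $\CC_p$ is algebraically closed, it is isomorphic to $U\mapsto U\otimes\CC_p$, and so $\varphi$ becomes an element of $M_p(\CC_p)$. By \cite{KatzMessing}, its eigenvalues on $\DD_v(H_p)$ are the Frobenius eigenvalues at $v$. Hence the identity component of the Zariski closure of the group generated by the semisimple part of $\varphi$ is a maximal torus of $M_{p,\CC_p}$.

The Hodge--Tate decomposition is given by a cocharacter of $M_{p,\CC_p}$ \cite[\S1]{SerreHT}. With the appropriate sign, its weight multiplicities on each $U$ are the numbers $\dim\gr^i\DD_v(U)$. Conjugate it into the above torus, and take the grading that it defines.
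\end{proof}

\subsection{Degrees of subrepresentations}
Suppose that $p$ splits completely in $K$, and that $W$ has good reduction above $p$. For a subrepresentation $A\subset H_p$ and $v\mid p$, put
\[
\deg_vA=\sum_i(i-w/2)\dim\gr^i\DD_v(A).
\]
The next lemma is a variant of the purity argument in \cite[\S2]{LV}.

\begin{lemma}\label{lem:degree}
We have $\sum_{v\mid p}\deg_vA=0$. In particular $\deg_vA\ge0$ for some $v\mid p$.
\end{lemma}
\begin{proof}
Let $\chi$ be the determinant of $\mathrm{Ind}_K^\QQ A$. It is a character of $\mathrm{Gal}(\overline\QQ/\QQ)$, unramified almost everywhere and pure of weight $w[K:\QQ]\dim A$. At $p$ it is crystalline, with filtration jump $t=\sum_v\sum_ii\dim\gr^i\DD_v(A)$. By class field theory, $\chi$ is $\QQ_p(-t)$ times a character of finite order. Hence $2t=w[K:\QQ]\dim A$.
\end{proof}

\section{Degeneracy of integral points}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
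Suppose that $\Sigma=\YY(\OO_{K,S})$ is Zariski dense. We are free to enlarge $K$ and $S$, and we take $S$ as in \S\ref{sec:padic}. As $Y$ is irreducible, whenever $\Sigma$ is divided into finitely many parts we may replace it by one which is still dense.

Fix a prime $\ell$, and add the places above it to $S$. By Faltings's finiteness lemma \cite[Lem.~2.3]{LV}, the representations $\HH^w_{\text{\'et}}(X_{y,\overline K},\QQ_\ell)$ for $y\in\Sigma$ have only finitely many semisimplifications. So we may assume that they have just one. The Frobenius polynomials of the fibres $X_y$ then agree at all places outside $S$. By Chebotarev's theorem, their $p$-adic cohomology also has a single semisimplification for every $p$, and they have the same generic places outside $S$. By Theorem~\ref{thm:serre}, after enlarging $K$, there is an odd prime $p$ which splits completely in $K$ and such that all the places above it are generic and outside $S$.

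For $y\in\Sigma$, let $V_y$ be the $p$-adic \'etale fibre of $\VV$, with its pairing to $\QQ_p(-w)$. Choose a subspace $A_y\subset V_y$ which is maximal among the isotropic subrepresentations. Then $U_y=A_y^\perp/A_y$ has no non-zero isotropic subrepresentation. Every irreducible subrepresentation of $U_y$ is therefore non-degenerate and splits off, so $U_y$ is semisimple. Its constituents occur in a fixed semisimple representation. Hence we may assume that the $U_y$ are all isomorphic as Galois representations.

By Lemma \ref{lem:degree}, we may assume that there is one place $v\mid p$ with $\deg_vA_y\ge0$ for all $y\in\Sigma$. We may also assume that $\Sigma$ lies in one residue disc at $v$. By the crystalline comparison theorem and \S\ref{sec:padic}, each $\DD_v(V_y)$ is then identified with one space $D$, with its pairing and Frobenius $\varphi$, and with filtration $\Phi_v(y)$.

For each $y$, Lemma \ref{lem:grading} gives a grading of $D$, which we shift by $-w/2$. It satisfies $\dim D_j=h_j$, and $D_i\perp D_j$ unless $i+j=0$. It is obtained by assigning a degree in $[-k,k]$ to each eigenvalue of $\varphi$. There are finitely many such assignments, so we may assume that the grading is independent of $y$. The pairs $(\DD_v(A_y),\Phi_v(y))$ are compatible by Lemma \ref{lem:grading}, and they satisfy
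\[
\sum_jj\dim\DD_v(A_y)_j=\deg_vA_y\ge0.
\]
Finally, we may assume that the numbers $\dim\DD_v(A_y)_j$ are independent of $y$.

We claim that these pairs are all equivalent. For $y,y'\in\Sigma$, an isomorphism $U_{y'}\cong U_y$ gives an isomorphism $\theta\colon\DD_v(U_{y'})\to\DD_v(U_y)$ of filtered $\varphi$-modules. Write $\langle\theta\alpha,\theta\beta\rangle=\langle g\alpha,\beta\rangle$. Then $g$ is a self-adjoint automorphism of the filtered $\varphi$-module $\DD_v(U_{y'})$. Over $\CC_p$, the inverse of $g$ has a square root $g'$ which is a polynomial in $g$. The map $\theta g'$ is an isometry of filtered $\varphi$-modules. It respects the gradings, since these are determined by the eigenvalues of $\varphi$. This proves the claim.

By Proposition \ref{prop:bound} and the hypotheses of the theorem, Proposition \ref{prop:codim} applies. So $\Phi_v(\Sigma)$ lies in a closed subset of $\FF$ of codimension at least $m$. This contradicts Lemma~\ref{lem:padic}.
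\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strong}]
The derived group of the generic Mumford--Tate group of $\VV$ is $G$, which is almost simple. The Hodge structure on its Lie algebra has a non-zero piece of type $(j,-j)$ with $j=2k$ in the symplectic case and $j=2k-1$ in the orthogonal case. So $\VV$ has level at least $3$ in the sense of \cite{BKU1}. By \cite[Thm.~1.5]{BKU1}, the union $\Delta_0$ of the strict special subvarieties of $Y_\CC$ of positive period dimension is a proper closed subset. Let $\Delta$ be the closure in $Y$ of the union of the irreducible subvarieties of $Y_{\overline\QQ}$ which have positive period dimension and lie in $\Delta_0$. This is a proper closed subset.

Let $Y'$ be an irreducible component of the Zariski closure of $\YY(\OO_{K',S})$. It is geometrically irreducible, as its rational points are dense. It suffices to show that $Y'$ lies in $\Delta$ if it has positive period dimension.

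Suppose not. Then $Y'_\CC$ lies in no strict special subvariety, so it is Hodge generic. Let $Y''\to Y'$ be a projective resolution of singularities over $K'$. The connected monodromy group of $\VV$ on $Y''$ is non-trivial, and it is normal in $G$ by \cite[Thm.~1]{Andre}. Hence it equals $G$. Therefore the pull-back of $\VV$ is the variable part of the pulled back family and has big monodromy. Its Hodge numbers are unchanged and its period dimension is at most $m$, so Theorem \ref{thm:main} applies to $Y''$. But after enlarging $S$, the resolution extends to a proper morphism of models. Every integral point of $Y'$ over which the resolution is an isomorphism then lifts to an integral point of $Y''$. These lifts are Zariski dense, which is a contradiction.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Complements of dual varieties}
We first record the standard source of big monodromy.

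\begin{lemma}\label{lem:lefschetz}
Let $W\subset\PP^N_\CC$ be a smooth projective variety. If the vanishing cohomology of its smooth hyperplane sections has positive Hodge level, then it is the variable part of their middle cohomology and has big monodromy.
\end{lemma}
\begin{proof}
The vanishing cohomology is absolutely irreducible, and its orthogonal complement is invariant. Its monodromy is either big or finite, by \cite[Thm.~5.10]{WeilI} and \cite[Thm.~4.4.1]{WeilII}. If it were finite, then the Hodge decomposition would be flat, and irreducibility would force the level to be zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dual}]
Put $n=\dim W-1$, and consider the family of smooth hyperplane sections over $Y$. By the residue sequence, the $(n,0)$-part of the vanishing cohomology has dimension $h^0(\omega_W(1))-h^0(\omega_W)$. This is positive as soon as $\omega_W(1)$ has a non-zero section. So in both cases the Hodge level is $n$, and this number is the top Hodge number. The period dimension is at most $N$. The result now follows from Lemma \ref{lem:lefschetz} and Theorem~\ref{thm:main}, applied over any finite extension of $K$.
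\end{proof}

\subsection{Complete intersections}
By \cite[Thm.~2.5]{SGA7}, the Hodge level of a type $T$ other than a quadric is
\[
n-2\left\lceil\frac{n+c+1-\sum_id_i}{\max_id_i}\right\rceil^+.
\]
This equals $n$ if the canonical bundle is nef, and is at least $n-2\lceil(n-1)/3\rceil$ if some $d_i\ge3$. This gives the ranges stated after Theorem \ref{thm:ci}. A complete intersection has \emph{good reduction} at $v$ if, after a linear change of coordinates over $K$, it extends to a point of $\Hilb_T$ over the local ring at $v$.

\begin{proof}[Proof of Theorem \ref{thm:ci}]
The scheme $\Hilb_T$ is smooth over $\ZZ$ with geometrically connected fibres. A general complete intersection of type $T$ is a hypersurface section of a smooth complete intersection of dimension $n+1$, and its primitive cohomology is the corresponding vanishing cohomology. So the universal family has big monodromy by Lemma \ref{lem:lefschetz}. Let $\Delta$ be given by Theorem \ref{thm:strong}. It is $\PGL_{n+c+1}$-invariant by construction.

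Enlarge $S$ so that $\OO_{K,S}$ is a principal ideal domain. For a complete intersection with good reduction outside $S$, the local choices of coordinates then glue to a free lattice in $K^{n+c+1}$. Hence it is linearly isomorphic to the generic fibre of a point of $\Hilb_T(\OO_{K,S})$. By Theorem \ref{thm:strong}, such points outside $\Delta$ give only finitely many polarised integral Hodge structures. By the quasi-finite Torelli theorem \cite[Thm.~2.8]{JL17}, they form finitely many linear isomorphism classes over $\CC$.

It remains to bound the twists. The stack $\mathcal C_T=[\PGL_{n+c+1}\backslash\Hilb_T]$ is of finite type over $\ZZ$ and has finite diagonal, by Benoist's separatedness theorem; see \cite[\S2.1]{JL17}. For such a stack, the twisting lemma of Javanpeykar and Loughran \cite[Prop.~4.19]{JL21} states that the map from isomorphism classes in $\mathcal C_T(\OO_{K,S})$ to isomorphism classes in $\mathcal C_T(\CC)$ has finite fibres. The theorem follows.
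\end{proof}

\begin{thebibliography}{99}

\bibitem{Andre}
Y.~Andr\'e.
Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part.
{\em Compositio Math.}, 82:1--24, 1992.

\bibitem{BT}
B.~Bakker and J.~Tsimerman.
The Ax--Schanuel conjecture for variations of Hodge structures.
{\em Invent. Math.}, 217:77--94, 2019.

\bibitem{BKU2}
G.~Baldi, B.~Klingler, and E.~Ullmo.
On the geometric Zilber--Pink theorem and the Lawrence--Venkatesh method.
{\em Expo. Math.}, 41:718--722, 2023.

\bibitem{BKU1}
G.~Baldi, B.~Klingler, and E.~Ullmo.
On the distribution of the Hodge locus.
{\em Invent. Math.}, 235:441--487, 2024.

\bibitem{CGMP}
R.~C. Chen, N.~Garcia-Fritz, S.~Mathur, and H.~Pasten.
Towards Lang--Vojta via degeneration.
{\em arXiv:2602.06956}.

\bibitem{HodgeII}
P.~Deligne.
Th\'eorie de Hodge II.
{\em Publ. Math. IH\'ES}, 40:5--57, 1971.

\bibitem{SGA7}
P.~Deligne.
Cohomologie des intersections compl\`etes.
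In {\em SGA 7 II}, Expos\'e XI, Lecture Notes in Math. 340. Springer, 1973.

\bibitem{WeilI}
P.~Deligne.
La conjecture de Weil I.
{\em Publ. Math. IH\'ES}, 43:273--307, 1974.

\bibitem{WeilII}
P.~Deligne.
La conjecture de Weil II.
{\em Publ. Math. IH\'ES}, 52:137--252, 1980.

\bibitem{Fal83}
G.~Faltings.
Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern.
{\em Invent. Math.}, 73:349--366, 1983.

\bibitem{Fal02}
G.~Faltings.
A new application of Diophantine approximations.
In {\em A panorama of number theory or the view from Baker's garden}, pages 231--246. Cambridge Univ. Press, 2002.

\bibitem{JL17}
A.~Javanpeykar and D.~Loughran.
Complete intersections: moduli, Torelli, and good reduction.
{\em Math. Ann.}, 368:1191--1225, 2017.

\bibitem{JL21}
A.~Javanpeykar and D.~Loughran.
Arithmetic hyperbolicity and a stacky Chevalley--Weil theorem.
{\em J. Lond. Math. Soc. (2)}, 103:846--869, 2021.

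\bibitem{Ji}
C.~Ji.
Effectivity for bounds on points of good reduction in the moduli space of hypersurfaces.
{\em arXiv:2401.04981}.

\bibitem{KatzMessing}
N.~M. Katz and W.~Messing.
Some consequences of the Riemann hypothesis for varieties over finite fields.
{\em Invent. Math.}, 23:73--77, 1974.

\bibitem{Khe}
N.~Khelifa.
Global variations of Hodge structures of maximal dimension.
{\em arXiv:2412.07053}.

\bibitem{KM}
T.~Kr\"amer and M.~Maculan.
Arithmetic finiteness of very irregular varieties.
{\em arXiv:2310.08485}.

\bibitem{LP92}
M.~Larsen and R.~Pink.
On $\ell$-independence of algebraic monodromy groups in compatible systems of representations.
{\em Invent. Math.}, 107:603--636, 1992.

\bibitem{LP97}
M.~Larsen and R.~Pink.
A connectedness criterion for $\ell$-adic Galois representations.
{\em Israel J. Math.}, 97:1--10, 1997.

\bibitem{LS}
B.~Lawrence and W.~Sawin.
The Shafarevich conjecture for hypersurfaces in abelian varieties.
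{\em arXiv:2004.09046}.

\bibitem{LV}
B.~Lawrence and A.~Venkatesh.
Diophantine problems and $p$-adic period mappings.
{\em Invent. Math.}, 221:893--999, 2020.

\bibitem{SerreHT}
J.-P. Serre.
Groupes alg\'ebriques associ\'es aux modules de Hodge--Tate.
{\em Ast\'erisque}, 65:155--188, 1979.

\bibitem{SerreRibet}
J.-P. Serre.
Lettres \`a Ken Ribet du 1/1/1981 et du 29/1/1981.
In {\em \OE uvres IV}, no.~133. Springer, 2000.

\bibitem{Zan}
U.~Zannier.
On the integral points on the complement of ramification-divisors.
{\em J. Inst. Math. Jussieu}, 4:317--330, 2005.

\bibitem{Zuo}
K.~Zuo.
On the negativity of kernels of Kodaira--Spencer maps on Hodge bundles and applications.
{\em Asian J. Math.}, 4:279--301, 2000.

\end{thebibliography}

\end{document}
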